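\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ch}{\operatorname{ch}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Regular foliations on hyperk\"ahler manifolds]{Rational curves and regular foliations on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact irreducible hyperk\"ahler manifold, projective or not, carries no nontrivial regular holomorphic foliation. The proof attaches a Lagrangian fibration to such a foliation and studies the rational curves in its singular fibres.
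\end{abstract}

\maketitle

\section{Introduction}

A {\em regular foliation} of rank $r$ on a complex manifold $X$ is a holomorphic subbundle $F\subset T_X$ of rank $r$ which is closed under the Lie bracket. We always exclude the trivial cases $r=0$ and $r=\dim X$. Foliations with singularities exist on every projective manifold of dimension at least two, but regular ones are rare. The classical obstruction is Bott's vanishing theorem \cite{BB}: polynomials in the Chern classes of the normal bundle $N=T_X/F$ vanish in degrees greater than the codimension.

Regular foliations on compact surfaces were classified by Brunella \cite{Br}; in particular there are none on K3 surfaces. In higher dimension, Touzet conjectured that on a rationally connected manifold they all come from smooth fibrations, and Druel \cite{Dr} proved this for weak Fano manifolds. Much is also known about foliations with $c_1(F)=0$; see \cite{LPT} and the references therein.

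This article settles the existence problem for the higher-dimensional analogues of K3 surfaces. By a {\em hyperk\"ahler manifold} we mean a simply connected compact K\"ahler manifold $X$, of dimension $2n$, such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Smooth hypersurfaces in $X$ do carry regular foliations, defined by the kernel of $\sigma$, and these have been studied in depth \cite{HV, AC}. For $X$ itself we prove the following.

\begin{thm}\label{main}
A hyperk\"ahler manifold carries no regular foliation.
\end{thm}

\begin{rem}
Bott's theorem and the stability of $T_X$ give the result directly if $r=1$, if $r>n$, or if the N\'eron--Severi group of $X$ has no nonzero class which is isotropic for the Beauville--Bogomolov form. To our knowledge the remaining cases, with $2\le r\le n$, were open even for Hilbert schemes of points on K3 surfaces. The theory of foliations with $c_1(F)=0$ does not apply, since $F$ must have negative degree.
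\end{rem}

Regular foliations pull back under \'etale maps, so the theorem also covers Enriques manifolds.

\begin{cor}\label{cor}
A compact complex manifold whose universal cover is a hyperk\"ahler manifold carries no regular foliation.
\end{cor}

The proof of Theorem~\ref{main} is by contradiction. Deforming rational curves along the leaves, as in Miyaoka's work \cite{Mi}, we show that $\det N$ is nef and isotropic. It therefore defines a Lagrangian fibration $\pi\colon X\to\PP^n$. Here we rely on two recent theorems, available as preprints: the hyperk\"ahler SYZ conjecture, proved independently in \cite{O1} and \cite{EM}, and the identification of the base with projective space \cite{O2}, which extends a theorem of Hwang \cite{Hw}.

The main step is to show that the rational curves which sweep out the general singular fibres of $\pi$ cannot lie in leaves. If the divisor they cover is invariant, this contradicts the flatness of its normal bundle along the leaves. If it is not invariant, the vanishing cycles become tangent to $F$, and monodromy forces $r>n$. We deduce that $F$ is numerically flat on every fibre, however singular, and that its Chern classes come from $\PP^n$. Bott's theorem then makes all Chern numbers of $X$ vanish, whereas $\chi(\OO_X)=n+1$.

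The plan of the article is the following. Section~\ref{sec: bott} treats rational curves and the line bundle $\det N$. Section~\ref{sec: smooth} describes the foliation along the smooth fibres of $\pi$, and Section~\ref{sec: singular} along the singular ones. Theorem~\ref{main} is proved in Section~\ref{sec: main}.

\section{Bott vanishing and rational curves}\label{sec: bott}

From now on $X$ is a hyperk\"ahler manifold of dimension $2n$ with K\"ahler form $\omega$, and $F$ is a regular foliation of rank $r$ on $X$. We put $N=T_X/F$ and $L=\det N=\det F^*$. The Beauville--Bogomolov form $q$ satisfies the Fujiki relation $\int_X\alpha^{2n}=c_X\,q(\alpha)^n$ with $c_X>0$; we refer to \cite{Hu} for the basic theory.

Locally $F$ is the kernel of the differential of a submersion $u$ to $\C^{2n-r}$, which we call a {\em transverse chart}. The transition matrices of $N$ given by transverse charts are locally constant along the leaves. This defines the {\em parallel} sections of $N^*$ along a leaf. A prime divisor $E$ is {\em invariant} if $F$ is tangent to its smooth locus $E_{\rm reg}$.

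\begin{lemma}\label{bott}
\begin{enumerate}
\item Every homogeneous polynomial of degree greater than $2n-r$ in the Chern classes of $N$ vanishes in $H^*(X;\Q)$.
\item If $f\colon\PP^1\to X$ is tangent to $F$, then $\deg f^*L=0$.
\item If moreover $E$ is an invariant prime divisor and $f(\PP^1)$ meets $E_{\rm reg}$, then $f(\PP^1)\subset E_{\rm reg}$ and $\deg f^*\OO(E)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is Bott's theorem \cite{BB}. For the other two, note that $u\circ f$ is locally constant for every transverse chart $u$. Hence $f^*L$ has locally constant transition functions. An invariant divisor has reduced local equations which are functions of $u$, so the same holds for $f^*\OO(E)$, and $f^{-1}(E_{\rm reg})$ is open and closed.
\end{proof}

The kernel of $\sigma|_{E_{\rm reg}}$ is the {\em characteristic line bundle} of $E$. It is spanned by the Hamiltonian vector field of a reduced local equation of $E$, and is therefore isomorphic to $\OO(-E)|_{E_{\rm reg}}$.

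\begin{lemma}\label{invariant}
Let $E$ be an invariant prime divisor. No nonconstant map $f\colon\PP^1\to E$ whose image meets $E_{\rm reg}$ is tangent both to $F$ and to the characteristic line bundle.
\end{lemma}

\begin{proof}
By Lemma~\ref{bott}(3), $df$ would be a nonzero map from $T_{\PP^1}$, which has degree two, to $f^*\OO(-E)$, which has degree zero.
\end{proof}

The next lemma is a version of Miyaoka's bend-and-break along a foliation \cite{Mi}. The manifold $Y$ in the proof is the graphic neighbourhood of Bogomolov and McQuillan \cite{BM}.

\begin{lemma}\label{break}
Suppose that $X$ is projective and that $f\colon\PP^1\to X$ satisfies $\deg f^*F>0$. Then $f_*[\PP^1]$ is homologous to an effective cycle which contains a rational curve tangent to $F$.
\end{lemma}

\begin{proof}
Near the graph of $f$, the local equations $u(x)=u(f(z))$ define a complex submanifold $Y\subset\PP^1\times X$ of dimension $r+1$. The normal bundle of the graph in $Y$ is $f^*F$. Hence the deformations of the graph in $Y$ which pass through $(0,f(0))$ form an analytic space of dimension at least
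\[\chi(f^*F\otimes\OO(-1))=\deg f^*F\ge1.\]

Fix a transverse chart $u$ at $f(0)$. Let $M$ be the set of morphisms $g\colon\PP^1\to X$ with $g(0)=f(0)$ such that $u\circ g$ and $u\circ f$ have the same germ at $0$. Each jet of $u\circ g$ is a polynomial in a jet of $g$, so $M$ is Zariski closed in $\operatorname{Hom}(\PP^1,X)$. We have just seen that $\dim_fM\ge1$. Choose a smooth connected curve $T^0$ with a nonconstant map to $M$ through $f$, and let $T$ be its smooth completion. The evaluation map $\PP^1\times T^0\to X$ sends the tangent direction of $T^0$ into $F$. This holds near $\{0\}\times T^0$ by the definition of $M$, and therefore everywhere.

Resolve the evaluation map by point blow-ups $S\to\PP^1\times T$, obtaining $e\colon S\to X$. Since $\{0\}\times T$ is contracted and the family is not constant, Mori's rigidity lemma gives an exceptional curve $R\subset S$ which is not contracted by $e$. It lies in a fibre of $S\to T$, so $e(R)$ belongs to an effective cycle homologous to $f_*[\PP^1]$.

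The curve $R$ also lies in a fibre of $z\colon S\to\PP^1$. At a general point of $R$ we can write $z-z_0=s^k$, where $s$ is a coordinate defining $R$. Every local section $\eta$ of $N^*$ satisfies $e^*\eta\wedge dz=0$, hence $e^*\eta\wedge ds=0$. Thus $e^*\eta$ vanishes on $R$, and $e(R)$ is tangent to $F$.
\end{proof}

\begin{prop}\label{nef}
The class $c_1(L)$ is nonzero, nef and isotropic, and $r\le n$.
\end{prop}

\begin{proof}
Lemma~\ref{bott}(1) gives $L^{2n}=0$. So $q(L)=0$, and
\[(\omega+tL)^{2n}=c_X\bigl(q(\omega)+2t\,q(\omega,L)\bigr)^n.\]
The bundle $T_X$ is stable, because Ricci-flat metrics on $X$ have irreducible holonomy. Hence $L\cdot\omega^{2n-1}>0$, that is, $q(\omega,L)>0$. The coefficient of $t^n$ then shows that $L^n\neq0$, so $n\le 2n-r$ by Lemma~\ref{bott}(1).

Suppose that $L$ is not nef. Then for some $t>0$ the class $\alpha=\omega+tL$ is nef but not K\"ahler, and $q(\alpha)>0$. A class in the positive cone is K\"ahler if it is positive on all rational curves \cite{Bo}. So there is a rational curve $C$ with $\alpha\cdot C=0$, and then $L\cdot C<0$.

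Let $\gamma$ be the rational $(1,1)$-class which is dual to $C$ under $q$. For large $k$ we have $q(kL-\gamma)>0$, so $X$ is projective by Huybrechts' criterion \cite{Hu}. Lemma~\ref{break}, applied to the normalisation of $C$, gives a rational curve $R$ tangent to $F$, and $\alpha\cdot R=0$ because $\alpha$ is nef. Since $L\cdot R=0$ by Lemma~\ref{bott}(2), we get $\omega\cdot R=0$, which is absurd.
\end{proof}

\section{The foliation along the smooth fibres}\label{sec: smooth}

We first collect the results on Lagrangian fibrations that we need. By Proposition~\ref{nef} they apply to $L$.

\begin{thm}\label{syz}
Let $L$ be a line bundle on a hyperk\"ahler manifold $X$ such that $c_1(L)$ is nonzero, nef and isotropic. There is a surjective holomorphic map $\pi\colon X\to B=\PP^n$ with connected fibres such that $c_1(L)$ is a positive rational multiple of $h=\pi^*c_1(\OO(1))$. Moreover:
\begin{enumerate}
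\item every component of every fibre is Lagrangian, so $\pi$ is flat, and the smooth fibres are abelian varieties;
\item $\pi$ is projective over a neighbourhood of each point of $B$;
\item for a smooth fibre $A$, the monodromy representation on $H_1(A;\R)$ is semisimple, and its invariant alternating forms are the multiples of $[\omega|_A]$.
\end{enumerate}
\end{thm}

Semiampleness of $L$ is proved in \cite{O1,EM}. Statement (1) is due to Matsushita \cite{Ma1,Ma2}, and (2) to Campana \cite{Ca}. When $X$ is projective, the base is $\PP^n$ by \cite{O2}, and (3) follows from Deligne's semisimplicity and invariant cycle theorems \cite{De}, because $H^2(X;\R)\to H^2(A;\R)$ has rank one \cite{HM}.

These last two facts pass to nonprojective $X$ by Verbitsky's degenerate twistor deformation \cite{Ve}. If $\eta$ is the pull-back of a Fubini--Study form on the base, then $\sigma+\tau\eta$ defines a complex structure $X_\tau$ for which the same map $\pi$ is holomorphic. Take a rational class $a$ close to $[\omega]$ and put $\tau=-q(a,\sigma)/q(a,\eta)$. Then $\tau$ is small, so $X_\tau$ is hyperk\"ahler. It is projective, since $a$ is of type $(1,1)$ on it and $q(a)>0$.

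We write $X_b=\pi^{-1}(b)$. A covector $\xi\in\Omega_{B,b}$ defines a vector field $H_\xi$ along $X_b$ by $\sigma(H_\xi,\cdot)=\pi^*\xi$. If $A=X_b$ is smooth, this gives identifications
\[\Omega_{B,b}=H^0(A,T_A)=H_1(A;\R),\qquad T_{B,b}=H^0(A,\Omega^1_A).\]
A vector $w\in T_{B,b}$ corresponds to the form $\sigma(\cdot,\tilde w)|_A$, where $\tilde w$ is any local lift of $w$. The value of this form on $H_\xi$ is $\xi(w)$. Its {\em Hodge norm} is given by $\|w\|^2=\int_A i\,w\wedge\bar w\wedge\omega^{n-1}$.

\begin{lemma}\label{VG}
There are a dense Zariski open set $U\subset B$, over which $\pi$ is smooth, and algebraic subbundles $V\subset\Omega_U$ and $G\subset T_U$, such that $\xi\mapsto H_\xi$ and $d\pi$ give an exact sequence
\[0\to\pi^*V\to F\to\pi^*G\to0\]
on $\pi^{-1}(U)$. The subbundle $G$ is integrable.
\end{lemma}

\begin{proof}
On a smooth fibre $A$, the bundle $T_X|_A$ is an extension of the trivial bundle $\pi^*T_B|_A$ by the trivial bundle $T_A$. A subsheaf of a trivial bundle has degree at most zero. If it is saturated and has degree zero, then its Pl\"ucker coordinates are constant, so it is a constant subbundle.

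Since $F|_A$ has degree zero, both the kernel and the image of $d\pi$ on $F|_A$ have degree zero. The kernel is saturated in $T_A$, hence constant. The quotient of $F|_A$ by the kernel is then a vector bundle of degree zero. It maps to the saturation of the image with a determinant which cannot vanish, so the image is constant too.

This gives the exact sequence over the open set of smooth fibres along which $d\pi|_F$ has maximal rank. There $V$ is the kernel of $\Omega_B\to\pi_*N$, and the annihilator of $G$ is the kernel of $\Omega_B\to\pi_*F^*$. Both are therefore algebraic. Finally, sections of $G$ lift locally to sections of $F$, so $G$ is closed under the Lie bracket.
\end{proof}

We extend $G$ to a saturated subsheaf of $T_B$, which is an integrable subbundle outside a set of codimension at least two. Let $W\subset T_U$ be the annihilator of $V$. We regard it as a bundle of holomorphic one-forms on the fibres. For $x\in\pi^{-1}(U)$, restriction to the tangent space of the fibre is a surjection
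\begin{equation}\label{restriction}
N^*_x\longrightarrow W_{\pi(x)}.
\end{equation}

\begin{lemma}\label{flat}
Gauss--Manin transport along the leaves of $G$ in $U$ preserves $W$ and the Hodge norm on $W$. Along a path in $\pi^{-1}(U)$ tangent to $F$, the map \eqref{restriction} sends parallel sections of $N^*$ to Gauss--Manin parallel sections.
\end{lemma}

\begin{proof}
Let $b(s)$ be a path in $U$ tangent to $G$, and put $A_s=X_{b(s)}$. By Lemma~\ref{VG} we can lift $b'(s)$ to a smooth field of vectors in $F$ along $A_s$. Its flow consists of diffeomorphisms $\phi_s\colon A_0\to A_s$ which move each point inside its leaf. Consequently, for transverse charts $u$ at $x$ and $u'$ at $\phi_s(x)$, we have $u'\circ\phi_s=\psi\circ u$ near $x$. Here $\psi$ is a holonomy map, so it is holomorphic.

The restriction of $u'$ to $A_s$ has constant rank and kernel $V_{b(s)}$. Hence a local primitive of a form $w\in W_{b(s)}$ is a holomorphic function of $u'$. It follows that $\phi_s^*w$ is a holomorphic one-form on $A_0$ which vanishes on $V_{b(0)}$. This proves that $W$ is preserved. The Hodge norm is preserved because it depends only on cohomology classes.

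Given a path $\gamma$ tangent to $F$, we take $b=\pi\circ\gamma$ and choose the lift so that $\gamma$ is a trajectory. Differentiating $u'\circ\phi_s=\psi\circ u$ at $\gamma(0)$ gives the last statement.
\end{proof}

The use of monodromy in the next lemma follows an argument of Voisin \cite{Vo}.

\begin{lemma}\label{monodromy}
Suppose that, over some nonempty open subset of $U$, a nonzero locally constant family of classes in $H_1(X_b;\R)$ lies in $V$. Then $G=0$.
\end{lemma}

\begin{proof}
Fix $b$ in this open set and put $P=H_1(X_b;\R)$. Let $\Lambda\neq0$ be the space of classes in $P$ whose locally constant extension lies in $V$ near $b$. A locally constant class is a holomorphic section of $\Omega_U$. By analytic continuation, $\Lambda$ is therefore invariant under $\pi_1(U)$.

The only nonzero invariant subspace of $P$ which is symplectic for $[\omega]$ is $P$ itself. Otherwise, composing $[\omega]$ with the orthogonal projection onto such a subspace would contradict Theorem~\ref{syz}(3). Apply this to an invariant complement of $\Lambda\cap\Lambda^\perp$ in $\Lambda$: either $\Lambda=P$ or $\Lambda$ is isotropic. In the second case apply it to an invariant complement of $\Lambda$ in $\Lambda^\perp$, which shows that $\Lambda$ is Lagrangian.

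The class $[\omega]$ is a K\"ahler form on the complex vector space $P=\Omega_{B,b}$, so in both cases $\Lambda$ spans $P$ over $\C$. Thus $V$ has rank $n$. Since $r\le n$, we get $G=0$.
\end{proof}

\section{The foliation along the singular fibres}\label{sec: singular}

In this section we assume $n\ge2$. We begin with the fibres over general points of a hypersurface, and then pass to arbitrary fibres.

\begin{dfn}
Let $Z$ be an irreducible component of a fibre of $\pi$, with its reduced structure, and let $\nu\colon\tilde Z\to Z$ be a resolution. Degrees on $\tilde Z$ are taken with respect to $\nu^*\omega^{n-1}$, so that $\deg\nu^*F=0$. We say that $F$ is {\em semistable on $Z$} if $\nu^*F$ has no subsheaf of positive degree. This does not depend on the resolution.
\end{dfn}

\begin{prop}\label{codim one}
Let $\Delta\subset B$ be an irreducible hypersurface. For general $b\in\Delta$, the bundle $F$ is semistable on every component of $X_b$.
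\end{prop}

The first step of the proof uses Hamiltonian vector fields and characteristic curves in the manner of Hwang and Oguiso \cite{HO}. We do not need their classification of general singular fibres.

\begin{proof}
Let $\mu\colon\tilde X\to X$ be a sequence of blow-ups over $\pi^{-1}(\Delta)$ which makes this divisor a simple normal crossing divisor. We take $b$ so general that the following conditions hold.
\begin{itemize}
\item[(a)] Near $b$ there are coordinates $(t,y_2,\dots,y_n)$, centred at $b$, such that $\Delta=\{t=0\}$ and $\{t\neq0\}\subset U$, and such that $G$ is spanned by some of the coordinate fields $\partial_t,\partial_2,\dots,\partial_n$. This is possible because, near a general point of $\Delta$, the subbundle $G$ is either everywhere tangent or everywhere transverse to $\Delta$.
\item[(b)] All strata of the normal crossing divisor are submersive over $\Delta$ at the points above $b$. At such a point $\tilde X$ has coordinates $(x_1,\dots,x_{n+1},y_2,\dots,y_n)$ with $t=x_1^{m_1}\cdots x_k^{m_k}$.
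\item[(c)] Each component $Z$ of $X_b$ lies in a unique component $E$ of $\pi^{-1}(\Delta)$. At a general point of $Z$, the divisor $E$ is smooth and $\mu$ is an isomorphism.
\item[(d)] If $F$ is tangent to $E$ along $Z$, then $E$ is invariant. If $F$ contains the characteristic line of $E$ along $Z$, then it does so along all of $E_{\rm reg}$.
\end{itemize}
Conditions (c) and (d) hold for general $b$ because a proper analytic subset of $E$ meets a general fibre over $\Delta$ in dimension less than $n$.

Suppose that $F$ is not semistable on a component $Z\subset E$ of $X_b$.

\medskip\noindent
{\em Step 1: $Z$ is uniruled, $F$ contains the characteristic line bundle of $E$, and $E$ is not invariant.}

Let $\tilde E\subset\tilde X$ be the strict transform of $E$. By (b) and (c), a component $\tilde Z$ of the fibre of $\tilde E\to\Delta$ gives a resolution $\nu\colon\tilde Z\to Z$. By (b) again, the differentials $dy_2,\dots,dy_n$ are independent on $X$ near $X_b$. Hence $Y=\{y_2=\dots=y_n=0\}$ is a manifold of dimension $n+1$ with trivial normal and canonical bundles. It is fibred over a disc by $t$, and $Z$ is a component of the central fibre. Since this fibre is a principal divisor,
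\[\deg\nu^*\OO_Y(Z)\le0.\]

Let $\mathcal T$ be the kernel of the map $\nu^*T_Y\to\nu^*\OO_Y(Z)$ given by the differential of a local equation of $Z$. At a general point it is the Lagrangian subspace $T_Z$. The fields $H_{dy_j}$ are therefore sections of $\mathcal T$. Define
\[\theta_j\colon\mathcal T\to\OO_{\tilde Z},\qquad\theta_j(v)=\sigma\bigl(v,d\mu(\partial/\partial y_j)\bigr),\qquad 2\le j\le n,\]
using the coordinates in (b). This is independent of the coordinates, because two choices of $\partial/\partial y_j$ differ along $\tilde Z$ by a vector tangent to $\tilde Z$. We have $\theta_j(H_{dy_k})=\delta_{jk}$. So the common kernel $\mathcal K$ of the $\theta_j$ has rank one and $\mathcal T=\mathcal K\oplus\OO^{n-1}$. At a general point, $\mathcal K$ is the characteristic line of $E$.

The successive quotients of the filtration
\[\mathcal K\subset\mathcal T\subset\nu^*T_Y\subset\nu^*T_X\]
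are $\OO^{n-1}$, a subsheaf of $\nu^*\OO_Y(Z)$, and $\OO^{n-1}$. Thus $\nu^*T_X/\mathcal K$ has no subsheaf of positive degree. As $\nu^*F$ does have one, we conclude that $\mathcal K\subset\nu^*F$ and $\deg\mathcal K>0$.

It follows that either $\deg\nu^*\OO_Y(Z)<0$ or $Z$ is singular in codimension one, for otherwise all three quotients would have degree zero, and so would $\mathcal K$. By adjunction, $\deg K_{\tilde Z}$ is $\deg\nu^*\OO_Y(Z)$ minus the degree of the conductor, so it is negative. Hence $K_{\tilde Z}$ is not pseudoeffective, and the projective manifold $\tilde Z$ is uniruled \cite{BDPP}.

The holomorphic one-forms $\theta_j\circ d\nu$ vanish on rational curves. A rational curve through a general point of $Z$ is therefore tangent to the characteristic line, and hence to $F$. By Lemma~\ref{invariant}, $E$ is not invariant. By (d), $F$ contains the characteristic line along all of $E_{\rm reg}$.

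In particular $t$ is not constant along the leaves of $F$, so $\partial_t\in G$ in (a). Let $M$ denote the monodromy around $\Delta$, acting on the first homology and cohomology of the fibres over $\{t\neq0\}$.

\medskip\noindent
{\em Step 2: $M$ is not the identity.}

Dividing a holomorphic volume form of $Y$ by $dt$ gives holomorphic $n$-forms $\psi_t$ on the smooth fibres. Put $v(t)=\int|\psi_t|^2$. By Fubini's theorem, $v$ is integrable near $t=0$.

Suppose that $M$ is the identity. The period map of $Y$ is then a holomorphic map from the punctured disc to Siegel space, which is a bounded domain, so it extends across $0$. Hence the bundle of holomorphic $n$-forms on the fibres has a holomorphic frame whose norm is bounded above and below. The coefficient of $\psi_t$ in this frame is square integrable, so it extends holomorphically, and $v$ is bounded.

Near a general point of $Z$ write $t=s^m$, where $s$ is a coordinate. There $\psi_t$ is $s^{1-m}$ times a nowhere vanishing holomorphic relative form. Boundedness of $v$ forces $m=1$. By Fatou's lemma, $\psi_0$ is then a nonzero square integrable holomorphic $n$-form on a Zariski open subset of $Z$. It extends to $\tilde Z$, which is impossible as $\tilde Z$ is uniruled.

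\medskip\noindent
{\em Step 3: $M$ acts trivially on $W$.}

Let $|\cdot|$ be the Euclidean norm in the coordinates (a). Near $b$, for $t\neq0$, there is a constant $C$ such that
\begin{equation}\label{norms}
|w|\le C\|w\|\quad\text{for all }w\in T_B,\qquad\|\partial_j\|\le C,\qquad\|t\partial_t\|\le C.
\end{equation}
The first inequality holds because the form $w$ takes the constant value $\xi(w)$ on $H_\xi$, the fields $H_\xi$ are bounded for $|\xi|\le1$, and the fibres have constant volume. For the others, (b) shows that $\partial_j$ and $t\partial_t$ lift locally to holomorphic vector fields on $\tilde X$. The corresponding one-forms on the fibres are therefore bounded for a K\"ahler metric on $\tilde X$, and the fibres have constant volume for this metric too.

Let $\mathcal G$ be the local leaf of $G$ through $b$. By Lemma~\ref{flat}, $W$ is a flat unitary bundle on $\mathcal G\setminus\Delta$, with monodromy $M|_W$. Suppose that $M|_W$ is not the identity. Then there is a nonzero multivalued parallel section $w$ of $W$ with monodromy $e^{2\pi ia}$, where $0<a<1$. Write $w=t^a\zeta$, where $\zeta$ is a single-valued holomorphic section of $T_B$ on $\mathcal G\setminus\Delta$. Since $\|w\|$ is constant, $\|\zeta\|$ is a nonzero constant times $|t|^{-a}$.

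By the first inequality in \eqref{norms}, $\zeta$ extends holomorphically to $\mathcal G$. If $dt(\zeta)$ vanished at $b$, the other two inequalities would show that $\|\zeta\|$ is bounded on the $t$-axis. So $dt(\zeta)$ does not vanish at $b$, and near $b$ we have
\begin{equation}\label{lower}
|dt(w)|\ge c\,|t|^a\qquad\text{for some }c>0.
\end{equation}

Now take a general point $x\in Z$ and a local equation $s$ of $E$ at $x$ with $t=s^m$. By Step~1 and (d), $F$ is transverse to $E$ at $x$. So the leaf of $x$ contains a holomorphic disc $\gamma$ through $x$ which is parametrised by $s$. Its projection lies in $\mathcal G$. By \eqref{restriction} and Lemma~\ref{flat}, along the punctured disc $w$ is the restriction of a parallel section $\eta$ of $N^*$. As $F$ is regular, $\eta$ is holomorphic on the whole disc.

Let $H_s$ be the Hamiltonian vector field of $s$. The vector $H_s(x)$ spans the characteristic line, which lies in $F$, so $\eta(H_s)$ vanishes at $s=0$. Along $\gamma$ we obtain
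\[dt(w)=\eta(H_{dt})=m\,s^{m-1}\eta(H_s)=O(|s|^m)=O(|t|).\]
This contradicts \eqref{lower}. Hence $M$ acts trivially on $W$ over $\mathcal G\setminus\Delta$.

The same argument applies at every general point of $\Delta$ near $b$, since it only uses the properties of $E$ found in Step~1. The local leaves of $G$ through these points are dense in a neighbourhood of $b$. By continuity, $M$ acts trivially on $W$ at all points near $b$ with $t\neq0$.

\medskip
We can now conclude. By Step~3, every form in $W$ vanishes on the image of $M-1$ in homology. This image is therefore contained in $V$ over an open set, and it is nonzero by Step~2. Lemma~\ref{monodromy} gives $G=0$, whereas $\partial_t\in G$.
\end{proof}

Recall that a vector bundle on a projective variety is {\em numerically flat} if both it and its dual are nef \cite{DPS}. The next lemma is an elementary form, for singular varieties, of results of Simpson \cite{Si} and Moriwaki \cite{Mo}.

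\begin{lemma}\label{bogomolov}
Let $Z$ be an irreducible projective variety of dimension $n\ge2$, let $H$ be an ample line bundle on $Z$, and let $\mathcal E$ be a vector bundle on $Z$. Suppose that there is a generically finite surjection $\Gamma\to Z$, with $\Gamma$ an irreducible projective variety, such that the pull-back of $\mathcal E$ has a full flag of subbundles whose quotients $Q_i$ satisfy $Q_i\cdot H^{n-1}=0$. Then $\ch_2(\mathcal E)\cdot H^{n-2}\le0$, and if equality holds then $\mathcal E$ is numerically flat.
\end{lemma}

\begin{proof}
Let $C\subset Z$ be an irreducible curve. For large $k$ choose sections $f_1,\dots,f_{n-1}$ of $H^k$ which cut out a curve containing $C$, and choose general sections $g_1,\dots,g_{n-1}$. Let $S_0\subset Z\times\PP^1$ be defined by the equations $f_i+\lambda g_i=0$.

The tuples of sections whose common zero set has dimension at least two form a set of codimension at least two. Hence all fibres of $S_0\to\PP^1$ are curves, and every component of $S_0$ is a surface dominating $\PP^1$. By Bertini's theorem, the general fibre and its preimage in $\Gamma$ are reduced and irreducible. Thus $S_0$ is irreducible, and its class pushes forward to $(n-1)(kH)^{n-2}$ on $Z$.

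Let $S$ be a resolution of the component of the preimage of $S_0$ in $\Gamma\times\PP^1$ which dominates $\PP^1$. Each $Q_i$ has degree zero on the general fibre of $S\to\PP^1$. By the Hodge index theorem $Q_i^2\le0$ on $S$, with equality only if $Q_i$ is numerically a multiple of the fibre. Since $\sum Q_i^2$ is a positive multiple of $\ch_2(\mathcal E)\cdot H^{n-2}$, the inequality follows.

If equality holds, each $Q_i$ has degree zero on every component of the fibre over $\lambda=0$. One of these components maps onto $C$. Therefore $\mathcal E|_C$ and its dual are nef.
\end{proof}

Shrink $U$ so that $V$ and $G$ have algebraic frames on $U$. By Lemma~\ref{VG}, these frames define a full flag
\begin{equation}\label{flag}
0=F_0\subset F_1\subset\dots\subset F_r=F\qquad\text{on }\pi^{-1}(U)
\end{equation}
and trivialisations of its quotients. Both the flag and the trivialisations are meromorphic on $X$.

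\begin{prop}\label{all fibres}
The bundle $F$ is numerically flat on every fibre of $\pi$.
\end{prop}

\begin{proof}
Let $\ell\subset B$ be a line which meets $U$. By flatness, $\pi^{-1}(\ell)$ is irreducible and has class $h^{n-1}$. Resolve it by blow-ups over $\ell\setminus U$, obtaining a manifold $Y\to\ell$ on which the fibres have simple normal crossings and \eqref{flag} extends to a flag of subbundles. The quotients have the form $\OO(D_i)$, with $D_i$ supported in fibres. Hence
\begin{equation}\label{height}
\sum_{i=1}^rD_i^2\cdot\omega^{n-1}=2\ch_2(F)\cdot h^{n-1}\cdot\omega^{n-1}.
\end{equation}
The right-hand side does not depend on $\ell$.

First let $\ell$ be general, so that $\pi^{-1}(\ell)$ is smooth and Proposition~\ref{codim one} applies at the points of $\ell\setminus U$. Let $\sum m_k\Gamma_k$ be the fibre of $Y$ over such a point. Put $\Lambda_j=-(D_1+\dots+D_j)$; then $\OO(\Lambda_j)$ is a quotient of the pull-back of $\bigwedge^jF^*$. We claim that
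\[\Lambda_j\cdot\Gamma_k\cdot\omega^{n-1}\ge0.\]
If the image of $\Gamma_k$ in $X$ has dimension $n$, this is semistability. If it has dimension $n-1$, the number is a positive multiple of the degree of $\Lambda_j$ on a curve contracted in $X$, and the pull-back of $F$ is trivial on such a curve. If the image is smaller, the number is zero.

The sum of these numbers with weights $m_k$ is the degree of $\Lambda_j$ on a general fibre, which is zero. So they all vanish. It follows that $D_i^2\cdot\omega^{n-1}=0$ for all $i$, and both sides of \eqref{height} are zero.

Now let $b\in B$ be arbitrary, and take for $\ell$ a line through $b$ which meets $U$. Let $\sum m_k\Gamma_k$ be a fibre of $Y$, and let $D=\sum a_km_k\Gamma_k$ be a divisor supported on it. We have Zariski's identities
\begin{align*}
D\cdot\Gamma_k&=\sum_{l\neq k}(a_l-a_k)\,m_l\,\Gamma_l\cdot\Gamma_k,\\
D^2&=-\sum_{k<l}(a_k-a_l)^2\,m_km_l\,\Gamma_k\cdot\Gamma_l.
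\end{align*}
Apply them to the parts of the $D_i$ in the various fibres. Since \eqref{height} vanishes, the second identity gives $a_k=a_l$ whenever the image of $\Gamma_k\cap\Gamma_l$ in $X$ has dimension $n-1$.

By Theorem~\ref{syz}(2) there is a relatively ample line bundle $H$ near $X_b$. The first identity now shows that $D_i\cdot\Gamma_k\cdot H^{n-1}=0$ for every component $\Gamma_k$ over $b$. Each component $Z$ of $X_b$ is dominated by some $\Gamma_k$, so Lemma~\ref{bogomolov} gives $\ch_2(F|_Z)\cdot H^{n-2}\le0$.

By flatness, the sum of these numbers, weighted by the multiplicities of the components of $X_b$, equals the corresponding number on a nearby fibre over $U$. That number is zero by \eqref{flag}. So equality holds for every $Z$, and Lemma~\ref{bogomolov} completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec: main}

It remains to turn Proposition~\ref{all fibres} into a statement about Chern classes.

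\begin{prop}\label{pullback}
The Chern character of $F$ is a polynomial in $h$ with rational coefficients.
\end{prop}

\begin{proof}
If $n=1$, then $F=L^{-1}$ and there is nothing to prove. Let $n\ge2$, and let $\bar X$ be the closure of the section \eqref{flag} in the flag bundle $\operatorname{Fl}(F)$. By Hironaka's flattening theorem \cite{Hi}, there is a birational morphism $\rho\colon B'\to B$, with $B'$ smooth and projective, such that the strict transform $X'\subset\operatorname{Fl}(F)\times B'$ of $\bar X$ is flat over $B'$. We shrink $U$ so that $\rho$ is an isomorphism over it. The fibres of $X'\to B'$ are projective, because those of $\pi$ are.

Let $\Lambda_j$ be the dual of the determinant of the tautological subbundle of rank $j$ on $X'$. It is a quotient of the pull-back of $\bigwedge^jF^*$, so it is nef on every fibre by Proposition~\ref{all fibres}. With respect to a K\"ahler class on $\operatorname{Fl}(F)\times B'$, its degree is zero on the fibres over $U$, and hence on every fibre cycle. Its degree is therefore zero on each component of each fibre. A nef line bundle of degree zero is numerically trivial. Thus the $\Lambda_j$, and with them the quotients $Q_1,\dots,Q_r$ of the tautological flag, are numerically trivial on all fibres.

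Let $X''$ be the normalisation of $X'$, with its maps $p\colon X''\to X$ and $\pi''\colon X''\to B'$. The fibres of $\pi''$ are connected and of dimension $n$. On $X''$ we have $Q_i=\OO(D_i)$, where $D_i$ is supported over $B'\setminus U$. Every component of $D_i$ maps onto a prime divisor of $B'$.

Let $P\subset B'$ be a prime divisor. Choose $a\in\Q$ so that $D=D_i-a\,\pi''^*P$ has nonnegative coefficients along all prime divisors over $P$, and at least one of these coefficients is zero. If they were not all zero, the support of $D$ would meet the general fibre over $P$ without containing it. By connectedness, $D$ would then have positive degree on some curve in that fibre, contrary to numerical triviality. Hence $D_i=\pi''^*P_i$ for a $\Q$-divisor $P_i$ on $B'$, and
\[\ch(F)=p_*\,\pi''^*\Bigl(\sum_{i=1}^re^{P_i}\Bigr).\]

The class in brackets is a rational combination of classes of general complete intersections $S\subset B'$ of very ample divisors. Since $\pi''$ and $\pi$ are equidimensional, every component of $\pi''^{-1}(S)$ or of $\pi^{-1}(\rho(S))$ meets the preimage of $U$. Over $U$ the two cycles agree. Therefore $p_*\pi''^*[S]=\pi^*[\rho(S)]$, which is a multiple of a power of $h$.
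\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $X$ carries a regular foliation $F$. By Proposition~\ref{nef} and Theorem~\ref{syz}, the class $h$ is a rational multiple of $c_1(N)$. By Proposition~\ref{pullback}, each homogeneous component of
\[\ch(T_X)=\ch(F)+\ch(N)\]
is then a polynomial in the Chern classes of $N$. The same holds for the component of degree $2n$ of the Todd class of $X$. Since $2n>2n-r$, this component vanishes by Lemma~\ref{bott}(1), and the Hirzebruch--Riemann--Roch theorem gives $\chi(\OO_X)=0$. But the holomorphic forms on $X$ are spanned by $1,\sigma,\dots,\sigma^n$, so $\chi(\OO_X)=n+1$. This contradiction proves the theorem.
\end{proof}

\end{document}
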